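# Convergence of the inverse σ_k-flow on every compact Kähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fang and Lai described the limit of the inverse $\sigma_k$-flow for symmetric metrics on certain projective bundles. We prove that the flow converges on every compact Kähler manifold, for every $k$, every pair of Kähler classes and every initial metric. No symmetry or stability is assumed. The limit is a canonical current that solves the inverse $\sigma_k$ equation at a birationally defined slope. The convergence is smooth outside a canonical proper analytic subset.

## 1. Introduction

Let $X$ be a compact connected Kähler manifold of dimension $n\ge2$. Let $\chi,\omega$ be Kähler forms in classes $\alpha,\beta$. Write $dd^c=i\partial\bar\partial$ and $\chi_\varphi=\chi+dd^c\varphi$.

Fix constants $a_1,\dots,a_n\ge0$, not all zero. For a positive $(1,1)$-form $A$ with eigenvalues $\lambda_1\le\dots\le\lambda_n$ relative to $\omega$, put
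$$S(A)=\sum_k a_k\sigma_k(\lambda_1^{-1},\dots,\lambda_n^{-1})=\sum_k a_k\binom nk\frac{A^{n-k}\wedge\omega^k}{A^n},$$
$$P(A)=\sum_k a_k\sigma_k(\lambda_1^{-1},\dots,\lambda_{n-1}^{-1}),\qquad D(A)=\lambda_1\cdots\lambda_n .$$
Let $c=\int S(\chi)\chi^n/\int\chi^n$. Let $F\in C^\infty(0,\infty)$ satisfy $F'<0$ and $xF''+F'\le0$. We study the flow
$$\partial_t\varphi=F(S(\chi_\varphi))-F(c),\qquad \varphi_0=0. \tag{1}$$
When $a_k=1$ and the other coefficients vanish, this is the general inverse $\sigma_k$-flow of [FL]. The case $k=1$, $F(x)=-x$ is the $J$-flow.

### Previous results

* **Stable case.** The flow converges smoothly when $\alpha$ contains a Kähler form with $P<c$ [SW, FLM, FL0, CS]. Numerical criteria for this condition are proved in [Ch, DP, So, FM1].
* **Symmetric data.** Fang and Lai [FL] found the singular limits for all $k$ under the Calabi ansatz on certain projective bundles. Datar, Mete and Song [DMS] completed and extended the case $k=1$. They also introduced the birational minimal slope and conjectured the general picture for the $J$-flow.
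* **Semistable case.** Murakami [Mu] proved existence and uniqueness of weak solutions for general $S$, and convergence as currents of the flow with $F(x)=-x$. For the $J$-equation, Fang and Ma [FM2] proved smoothness outside the null locus. Semistable Hessian type equations are also studied in [SH].
* **Unstable case, $k=1$.** Liu [Li] proved the conjecture of [DMS] on weak solutions. He also proved that the $J$-flow always converges as currents, and smoothly outside a proper analytic set.

To my knowledge, for $1<k<n$ in the unstable case without symmetry, neither a canonical solution nor any form of convergence was known. We prove both.

### Results

Let $\mathcal T$ be the set of closed positive $(1,1)$-currents in $\alpha$. It is convex and weakly compact. For $R\in\mathcal T$, the functions $S(R),P(R),D(R)$ are evaluated almost everywhere on the absolutely continuous part $R_{ac}$. On a semipositive form $A$ they are defined as limits of their values on $A+\varepsilon\omega$. We write $\nu(R,x)$ for Lelong numbers and $\langle\cdot\rangle$ for non-pluripolar products.

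Define
$$\zeta=\inf_{R\in\mathcal T}\operatorname{ess\,sup}S(R),\qquad \zeta_{\rm bir}=\inf_{\pi,E}\frac{\sum_k a_k\binom nk\gamma^{n-k}\cdot(\pi^*\beta)^k}{\gamma^n}.$$
Here $\pi:Y\to X$ is a modification with $Y$ a Kähler manifold, $E$ is an effective $\mathbb R$-divisor, and $\gamma=\pi^*\alpha-E$ is nef and big. We call the quotient the *slope* of $\gamma$. Finally, put
$$Z=\bigcap_{R\in\mathcal T,\ \operatorname{ess\,sup}P(R)<\zeta}\{x:\nu(R,x)>0\}.$$
For a closed set $Y\subset X$ let $d_Y=\min(1,\operatorname{dist}(\cdot,Y))$, with $d_\emptyset=1$.

**Theorem A.**

1. We have $\zeta=\zeta_{\rm bir}$. Exactly one $T\in\mathcal T$ satisfies $S(T)\le\zeta$ a.e. It solves
$$\zeta\langle T^n\rangle=\sum_k a_k\binom nk\langle T^{n-k}\rangle\wedge\omega^k, \tag{2}$$
and it is the only solution of (2) in $\mathcal T$ with $T_{ac}>0$ a.e.
2. The set $Z$ is a proper analytic subset, invariant under $\operatorname{Aut}^0(X)$. On $X\setminus Z$, the current $T$ is a smooth Kähler form with $S(T)=\zeta$. The set $Z$ is empty if and only if $S=c$ has a smooth Kähler solution in $\alpha$.
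3. For every Kähler form $\chi\in\alpha$ and every $F$ as above, the flow (1) exists for all time. The functions $\varphi_t-\sup\varphi_t$ converge to a potential of $T$ in $L^1(X)$ and in $C^\infty_{\rm loc}(X\setminus Z)$. There are constants $C,N$, independent of $t$, with
$$C^{-1}d_Z^{N}\,\omega\le\chi_{\varphi_t}\le C\,d_Z^{-N}\omega .$$
4. The Lelong numbers of $T$ do not depend on the choice of $\omega\in\beta$.

Section 8 applies this to the manifolds of [FL]. There we determine the slope and the concentrated mass for arbitrary $\omega$ and $\chi$, and show that singularities occur only on the zero section. Without symmetry we make no claim about cone angles or boundedness of potentials.

### Method

Like Liu [Li], we work with the analytic threshold $\zeta$, show that subsolutions at the threshold are solutions, and control the flow with a singular barrier. His regularization and duality arguments are formulated for the inverse trace, and his barrier comes from mass concentration. We use three different tools.

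* Kiselman's Legendre transform preserves upper bounds for $S$, $P$ and $1/D$, up to an arbitrarily small error (Section 3). A Bergman kernel regularization for convex constraints is given in [SH, Prop. 2.8]; we do not use it.
* The minimax theorem converts solutions of Monge–Ampère equations into subsolutions of our equation (Proposition 4).
* A second use of minimax gives a strict barrier without mass concentration (Proposition 6).

Combining duality, a Monge–Ampère equation and the Cauchy–Schwarz inequality is an idea of Chiose [Ci] and Popovici [Po]. The second order estimate in Section 6 adapts those of [SW, FLM, Sz].

## 2. Preliminaries

After rescaling $\omega$ and the $a_k$, we assume $\int\omega^n=1$. Functions on $X$ are integrated against $\omega^n$. A *density* is a smooth function $g>0$ with $\int g=1$. For $R\in\mathcal T$ put
$$V(R)=\int\langle R^n\rangle\le\alpha^n,\qquad W(R)=\sum_ka_k\binom nk\int\langle R^{n-k}\rangle\wedge\omega^k .$$

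We use the following known results.

**(F1)** [BEGZ; DDL, Thm 1.1]. Non-pluripolar products are closed and multilinear. Their total masses do not increase when the currents are replaced by more singular ones in the same classes. For currents with minimal singularities in nef and big classes, the masses are the intersection numbers, and the potentials are locally bounded outside a proper analytic set.

**(F2)** Let $R\in\mathcal T$ have $V(R)>0$ and locally bounded potentials outside a proper analytic set. For each density $g$ there is $R_g\in\mathcal T$ with
$$\langle R_g^n\rangle=V(R)\,g\,\omega^n,\qquad W(R_g)=W(R),\qquad \nu(R_g,\cdot)=\nu(R,\cdot).$$
This is [DDL, Thm 1.4], applied to the model envelope of a potential of $R$. The envelope has the same mixed masses as $R$ [DDL, Thm 2.3, Rem. 2.5, Prop. 3.1] and the same Lelong numbers [DDL0, Thm 1.1].

**(F3)** For $R\in\mathcal T$ we have $\langle R^p\rangle\wedge\omega^{n-p}\ge R_{ac}^p\wedge\omega^{n-p}$ and $\langle R^n\rangle_{ac}=R_{ac}^n$ (compare [Li, §2]).

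For bounded potentials the inequality follows from convolution and Fatou's lemma. The general case follows by plurifine locality. To get $\langle R^n\rangle_{ac}\le R_{ac}^n$, apply the mixed Monge–Ampère inequality [BEGZ, Prop. 1.11] locally to $\langle R\rangle\wedge H^{n-1}$. Then take absolutely continuous parts and minimize over a countable dense set of constant forms $H>0$.

**(F4)** [De, Prop. 3.7]. Let $v$ be $\chi$-psh. There are quasi-psh functions $\tilde v_m\ge v$ with analytic singularities, up to a bounded term, such that $\chi+dd^c\tilde v_m\ge-\varepsilon_m\chi$ with $\varepsilon_m\downarrow0$. In fixed coordinate charts and for small $r$,
$$\tilde v_m(x)\le\sup_{B(x,r)}v+C\big(1+|\log r|/m\big).$$

The functions $Q=S,P,1/D$ are nonincreasing in $A$ and nondecreasing in $\omega$. They satisfy $Q(A/b)\le b^nQ(A)$ for $b\ge1$. By Maclaurin's inequality, an upper bound for $S$ gives a positive lower bound for $D$. Fix a smooth radial probability density $\kappa$ supported in the unit ball of $\mathbb C^n$.

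**Lemma 1 (twisted averaging).** Let $Q\in\{S,P,1/D\}$, defined using the Euclidean metric. Let $A(\xi)$ be an integrable family of positive Hermitian matrices with determinant bounded away from zero. Let $J(\xi)$ be a matrix that is complex affine in $\xi$, with $J(0)=I$. Then
$$Q\Big(\int J^*AJ\,\kappa\,d\xi\Big)\le\int Q(A)\,\kappa\,d\xi .$$
In particular $Q$ is convex.

*Proof.* Let $B=\int J^*AJ\kappa$, $x_i=\log\lambda_i(B)$ and $y_i(\xi)=\log\lambda_i(A(\xi))$. The $y_i$ are integrable. Let the columns of $U$ be orthonormal eigenvectors for the $j$ smallest eigenvalues of $B$. By concavity of $\log\det$,
$$\sum_{i\le j}x_i\ge\int\log\det(U^*J^*AJU)\,\kappa\ge\sum_{i\le j}\int y_i\kappa+\int\log\det(U^*J^*JU)\,\kappa .$$
By the Cauchy–Binet formula, $\log\det(U^*J^*JU)$ is plurisubharmonic in $\xi$. It vanishes at $0$, so the last integral is nonnegative. Hence $\sum_{i\le j}(x_i-\int y_i\kappa)\ge0$ for every $j$.

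In the variables $\log\lambda_i$, the formula defining $Q$ is a nonnegative combination $q$ of exponentials of linear functions. So $q$ is convex. Since $x_1\le\dots\le x_n$, the numbers $p_i=-\partial_iq(x)$ satisfy $p_1\ge\dots\ge p_n\ge0$. Convexity and summation by parts give
$$\int q(y)\kappa\ge q(x)+\sum_ip_i\Big(x_i-\int y_i\kappa\Big)\ge q(x).\qquad\square$$

**Lemma 2 (minimax).** Let $Q=P$, or $Q=S+h/D$ with $h\ge0$ continuous.

(a) For each density $g$, the functional $R\mapsto\int gQ(R)$ is convex and lower semicontinuous on $\mathcal T$.

(b) Let $\mathcal K\subset\mathcal T$ be compact and convex. Suppose $\inf_{R\in\mathcal K}\int gQ(R)\le b$ for every density $g$. Then some $R\in\mathcal K$ satisfies $Q(R)\le b$ a.e.

*Proof.* Put $Q_\varepsilon(A)=Q(A+\varepsilon\omega)$. On semipositive forms it is bounded, convex and nonincreasing. In a chart it is continuous in the base point, uniformly in $A$. It increases to $Q$ as $\varepsilon\downarrow0$.

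Let $R_j\to R$, and suppose $Q_\varepsilon(R_j)\to f$ weak-$*$ in $L^\infty$. In a chart, Jensen's inequality gives
$$Q_\varepsilon(R_j*\kappa_r)\le Q_\varepsilon(R_j)*\kappa_r+o(1)\quad\text{as } r\to0,$$
uniformly in $j$. Let $j\to\infty$ and then $r\to0$. Lebesgue differentiation gives $Q_\varepsilon(R)\le f$ a.e. This proves (a) for $Q_\varepsilon$, and then for $Q$ by monotone convergence.

Sion's minimax theorem applies to $\int gQ_\varepsilon(R)$. It shows that the compact sets $\{R\in\mathcal K:Q_\varepsilon(R)\le b\text{ a.e.}\}$ are nonempty. They decrease as $\varepsilon\downarrow0$, so they have a common point. $\square$

In particular, the infimum defining $\zeta$ is attained. Since $S>0$, we get $\zeta>0$. Fix $D_0>0$ such that $S(A)\le\zeta+1$ implies $D(A)\ge D_0$.

## 3. Regularization

Call a $\chi$-psh function $\psi$ *tame* if it is smooth outside a proper analytic set $Z_\psi$ and, for some $C$,
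$$\chi_\psi\ge C^{-1}\omega,\qquad C\log d_{Z_\psi}-C\le\psi\le C^{-1}\log d_{Z_\psi}+C .$$
In that case $Z_\psi=\{\nu(\chi_\psi,\cdot)>0\}$.

**Proposition 3.** Let $R\in\mathcal T$ with $S(R)$ essentially bounded. There are tame functions $\psi_j$ with $Z_{\psi_j}\subset\{\nu(R,\cdot)>0\}$ such that, for each $Q\in\{S,P,1/D\}$,
$$\limsup_j\ \sup Q(\chi_{\psi_j})\le\operatorname{ess\,sup}Q(R),\qquad\limsup_jQ(\chi_{\psi_j})\le Q(R)\ \text{ a.e.}$$

*Proof.* We take Legendre transforms in charts, following Kiselman [Ki], and glue them as in [De].

Write $R=\chi_v$ and fix $\eta>0$. Choose finitely many coordinate balls $U_i''\Subset U_i'\Subset U_i$ such that the $U_i''$ cover $X$. Take them so small that the Euclidean forms $\omega_i$ satisfy $\omega_i\le\omega\le(1+\eta)\omega_i$ on $U_i$. Write $\chi=dd^ch_i$ on $U_i$, and put
$$v_i=v+h_i,\qquad v_{i,r}(x)=\int v_i(x+r\xi)\kappa(\xi)\,d\xi .$$
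The function $v_{i,r}(x)$ is smooth in $(x,r)$, convex in $\log r$, and at least $v_i(x)$. Below, $x$ lies near $\overline{U_i'}$, the parameter $\varepsilon$ is small, and constants $C$ do not depend on $\varepsilon$.

*Step 1: averages and suprema.* The function $g(r)=\sup_{B(x,r)}v_i$ is convex and increasing in $\log r$. Hence $g(3r)-g(r)\le C$ for small $r$, uniformly in $x$. Apply the submean inequality on $B(y,2r)$, where $y$ maximizes $v_i$ on $\overline{B(x,r)}$. It shows that the mean of $g(3r)-v_i\ge0$ over $B(x,r)$ is at most $C$.

Differentiating the kernel now gives $|\nabla v_{i,r}|\le C/r$. Therefore
$$\sup_{B(x,\varepsilon r)}v_i\le v_{i,r}(x)+C\varepsilon,\qquad \sup_{B(x,r)}v_i\le v_{i,r}(x)+C. \tag{3}$$

*Step 2: local transforms.* For $0<r<\varepsilon$ let $p(r)=-\varepsilon\log r-\varepsilon\log(\varepsilon-r)$. Its second derivative in $\log r$ is positive. Put
$$w_i(x)=\inf_{0<r<\varepsilon}\big(v_{i,r}(x)+p(r)\big)-h_i(x).$$
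This function is bounded above. By (F4) and (3), we can fix $m$ so large that $\tilde v=\tilde v_m$ satisfies $2\chi+dd^c\tilde v\ge0$ and
$$v_{i,r}+p(r)\ge\tilde v+\tfrac\varepsilon2|\log r|-C .$$
Let $Y=\{\tilde v=-\infty\}$. It is analytic, and it lies in $\{\nu(R,\cdot)>0\}$ because $\tilde v\ge v$. We have $w_i\ge\tilde v-C$. Outside $Y$ the infimum is attained at a unique nondegenerate critical point $r=e^{s(x)}$. So $s$ and $w_i$ are smooth there.

*Step 3: the Hessian.* Fix $x_0\notin Y$, and let $r_0=e^{s(x_0)}$ and $\ell=\partial s(x_0)$. Since $s(x)$ is the minimizer, replacing it by its first order Taylor polynomial changes $w_i$ by $O(|x-x_0|^4)$. After this replacement the term $p$ is convex in $x$. By circle invariance of $\kappa$, the term $v_{i,r}$ becomes
$$\int v_i\big(x+r_0e^{2\ell(x-x_0)}\xi\big)\kappa(\xi)\,d\xi .$$
The argument of $v_i$ is holomorphic in $x$. Its Jacobian at $x_0$ is $J(\xi)=I+2r_0\,\xi\otimes\ell$. Apply the chain rule to smoothings of $v_i$, pass to the limit, and discard the singular part of $R$. This gives
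$$\chi_{w_i}(x_0)\ge\int J(\xi)^*R_{ac}(x_0+r_0\xi)J(\xi)\,\kappa(\xi)\,d\xi .$$
Lemma 1 yields
$$Q(\chi_{w_i})\le(1+\eta)^n\sup_{r<\varepsilon}Q(R)*\kappa_r . \tag{4}$$

*Step 4: gluing.* Choose $K\ge1$ such that, on overlaps, a small ball of radius $r/K$ in one chart lies in the concentric ball of radius $r$ in the other. By (3),
$$v_{j,\varepsilon r/K}-h_j\le v_{i,r}-h_i+C\varepsilon .$$
Also $p(\varepsilon r/K)\le p(r)+\varepsilon\log(K/\varepsilon)$. Hence, on overlaps and outside $Y$,
$$|w_i-w_j|\le\delta:=C\varepsilon+\varepsilon\log(K/\varepsilon),$$
and $\delta\to0$ as $\varepsilon\to0$.

Fix smooth functions $b_i\le0$, equal to $0$ on $U_i''$ and to $-1$ near $\partial U_i'$. Let $w(x)$ be the regularized maximum, with parameter $\delta$, of the numbers $w_i(x)+4\delta b_i(x)$ over all $i$ with $x\in U_i'$. The $i$-th term does not contribute near $\partial U_i'$, so $w$ is smooth outside $Y$. At each point, $\chi_w+C\delta\chi$ dominates a convex combination of the forms $\chi_{w_i}$.

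Put $b=1+(C+3)\delta$ and $\psi=(w+\delta\tilde v)/b$. We take $\tilde v$ smooth outside $Y$, as the construction in [De] provides. Then $b\chi_\psi$ dominates the same convex combination plus $\delta\chi$. The function $\psi$ is bounded above, so it extends across $Y$. It is tame with $Z_\psi=Y$, by the Łojasiewicz inequality for $\tilde v$. By (4),
$$Q(\chi_\psi)\le b^n(1+\eta)^n\max_i\sup_{r<\varepsilon}Q(R)*\kappa_r ,$$
where the convolution is taken in the $i$-th chart.

The right side is at most $b^n(1+\eta)^n\operatorname{ess\,sup}Q(R)$. It tends a.e. to $(1+\eta)^nQ(R)$ as $\varepsilon\to0$. Take $\eta=1/j$. Choose $\varepsilon$ so that $b\le1+1/j$ and the error in this limit exceeds $1/j$ only on a set of measure at most $2^{-j}$. The Borel–Cantelli lemma finishes the proof. $\square$

## 4. The threshold

**Proposition 4 (slope inequality).** Let $R$ be as in (F2), and let $h\ge0$ be continuous. There is $R'\in\mathcal T$ with $\nu(R',\cdot)\ge\nu(R,\cdot)$ and
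$$S(R')+\frac h{D(R')}\le\frac{W(R)+\int h}{V(R)}\quad\text{a.e.}$$
In particular $W(R)\ge\zeta V(R)$.

*Proof.* The set $\mathcal K=\{R'\in\mathcal T:\nu(R',\cdot)\ge\nu(R,\cdot)\}$ is convex. It is compact by upper semicontinuity of Lelong numbers.

Given a density $g$, take $R_g\in\mathcal K$ from (F2). By (F3), $D(R_g)=V(R)g$ a.e. and $\int S(R_g)D(R_g)\le W(R)$. Hence
$$\int g\Big(S(R_g)+\frac h{D(R_g)}\Big)\le\frac{W(R)+\int h}{V(R)} .$$
Now apply Lemma 2(b). $\square$

**Proposition 5 (uniqueness).** Exactly one $T\in\mathcal T$ satisfies $S(T)\le\zeta$ a.e.

*Proof.* Existence was noted after Lemma 2. We first show that $S(R)\le\zeta$ a.e. forces $S(R)=\zeta$ a.e.

Let $R_j=\chi_{\psi_j}$ be given by Proposition 3. Then $b_j=\sup S(R_j)\ge\zeta$ tends to $\zeta$. By Proposition 4, for large $j$,
$$0\le D_0\int(b_j-S(R_j))\le b_jV(R_j)-W(R_j)\le(b_j-\zeta)\,\alpha^n .$$
So $\int S(R_j)\to\zeta$. The reverse Fatou lemma gives $\int S(R)\ge\zeta$, which proves the claim.

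Now suppose that $\chi_u$ and $\chi_v$ both satisfy $S\le\zeta$. Put $w=\log(e^u+e^v)$ and $q=e^{u-w}$, so that $0<q<1$ a.e. Then
$$(\chi_w)_{ac}\ge q(\chi_u)_{ac}+(1-q)(\chi_v)_{ac}+q(1-q)\,i\partial(u-v)\wedge\bar\partial(u-v).$$
For smooth functions this is an identity. The general case follows by convolving local potentials and applying Fatou's lemma, since psh functions lie in $W^{1,1}_{\rm loc}$.

Thus $S(\chi_w)\le\zeta$, with strict inequality wherever $d(u-v)\ne0$. By the claim, $d(u-v)=0$ a.e. So $u-v$ is constant. $\square$

The next proposition is the key step.

**Proposition 6 (strict gap).** Some $R\in\mathcal T$ satisfies $\operatorname{ess\,sup}P(R)<\zeta$.

*Proof.* Let
$$V_*=\lim_{\eta\downarrow0}\ \sup\Big\{\int D(R):R\in\mathcal T,\ S(R)\le\zeta+\eta\text{ a.e.}\Big\}\in[D_0,\alpha^n].$$
By Proposition 3 for $S$ and $1/D$, and Fatou's lemma, there are currents $R_j$ with tame potentials such that $\sup S(R_j)\to\zeta$ and $\liminf V(R_j)\ge V_*$. They satisfy $W(R_j)\le V(R_j)\sup S(R_j)$.

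Apply Proposition 4 to $R_j$ with $h=\varepsilon g$, and pass to a limit by Lemma 2(a). For every $\varepsilon>0$ and every density $g$, we obtain $R\in\mathcal T$ with
$$S(R)+\frac{\varepsilon g}{D(R)}\le\zeta+\frac\varepsilon{V_*}\quad\text{a.e.} \tag{5}$$

Put
$$K=2\int\operatorname{tr}_\omega\chi,\qquad \theta=\sum_k a_kK^{-k},\qquad V'=V_*-D_0/4>0 .$$
Fix $\varepsilon\le\min(V_*,\theta V'/2)$ so small that $S(R)\le\zeta+\varepsilon/V_*$ implies $\int D(R)\le V_*+D_0/4$. This choice does not depend on $g$.

Given $g$, take $R$ as in (5) and let $B=\{\operatorname{tr}_\omega R_{ac}>K\}$. By Chebyshev's inequality, $X\setminus B$ has measure at least $1/2$. On $X\setminus B$ we have $D(R)\ge D_0$ and
$$S(R)-P(R)=\lambda_n^{-1}\sum_ka_k\sigma_{k-1}(\lambda_1^{-1},\dots,\lambda_{n-1}^{-1})\ge\theta .$$
In particular $\int_BD(R)\le V'$. Put $m=\int_Bg$. The Cauchy–Schwarz inequality gives
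$$\int_B\frac{g^2}{D(R)}\ge\frac{m^2}{V'}\ge\frac{1-2(1-m)}{V'} .$$
Multiply (5) by $g$ and integrate:
$$\int gP(R)\le\zeta+\frac\varepsilon{V_*}-\theta(1-m)-\frac\varepsilon{V'}+\frac{2\varepsilon}{V'}(1-m)\le\zeta-\varepsilon\Big(\frac1{V'}-\frac1{V_*}\Big).$$
The last number is less than $\zeta$ and does not depend on $g$. Lemma 2(b) completes the proof. $\square$

## 5. Barriers and the set $Z$

A *barrier* is a tame function $\psi$ with $\sup P(\chi_\psi)<\zeta$.

**Proposition 7.**

(a) For each $\eta>0$ there is a barrier with $S(\chi_\psi)\le\zeta+\eta$.

(b) Every barrier has $Z_\psi\supset Z$, and some barrier has $Z_\psi=Z$.

(c) The set $Z$ is invariant under $\operatorname{Aut}^0(X)$.

*Proof.* (a) Take $R$ from Proposition 6 and a small $s>0$. The current $(1-s)T+sR$ has $\operatorname{ess\,sup}P<\zeta$ and $S\le(1-s)^{-n}\zeta$. Apply Proposition 3 to it.

(b) The inclusion holds by the definition of $Z$. Suppose $\operatorname{ess\,sup}P(R)<\zeta$. For small $s>0$, the current $(1-s)R+s\chi$ has the same property and has bounded $S$. So Proposition 3 gives a barrier with $Z_\psi\subset\{\nu(R,\cdot)>0\}$.

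Thus $Z$ is the intersection of the analytic sets $Z_\psi$ over all barriers. Since $X$ is compact, finitely many barriers $\psi_1,\dots,\psi_l$ suffice. Let $w=\log\sum e^{\psi_i}$. This function is locally bounded outside $Z$, and $\operatorname{ess\,sup}P(\chi_w)<\zeta$ by convexity. The previous paragraph, applied to $\chi_w$, gives a barrier with $Z_\psi\subset Z$.

(c) Take a barrier with $Z_\psi=Z$. If $f\in\operatorname{Aut}^0(X)$ is near the identity, then $f^*\omega$ is uniformly near $\omega$. Hence $\operatorname{ess\,sup}P(f^*\chi_\psi)<\zeta$, and so $Z\subset f^{-1}(Z)$. Such $f$ generate the group. $\square$

**Lemma 8.** Let $\psi$ be tame. Let $v\ge\psi-C$ be smooth on $X\setminus Z_\psi$, with $\chi_v>0$ there. Then $\inf S(\chi_v)\le\sup S(\chi_\psi)$.

*Proof.* For small $\varepsilon>0$, the function $v-(1+\varepsilon)\psi$ tends to $+\infty$ along $Z_\psi$. So it attains a minimum on $X\setminus Z_\psi$. At that point
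$$\chi_v\ge(1+\varepsilon)\chi_\psi-\varepsilon\chi\ge(1-C\varepsilon)\chi_\psi .$$
Let $\varepsilon\to0$. $\square$

## 6. Convergence of the flow

Put $G=F\circ S-F(\zeta)$ and $u_t=\varphi_t+(F(c)-F(\zeta))t$. With $\chi_t=\chi_{u_t}$, the flow becomes $\dot u=G(\chi_t)$. Let $M(t)=\sup u_t$ and $\tau=\operatorname{tr}_\omega\chi_t$.

We compute at a point in $\omega$-normal coordinates that diagonalize $\chi_t$. The linearized operator is
$$L=\partial_t-\sum_i G^i\partial_i\partial_{\bar i},\qquad G^i=\partial G/\partial\lambda_i>0 .$$
Since $L\dot u=0$, the function $S(\chi_t)$ stays in a fixed interval $[c_1,c_2]\subset(0,\infty)$. Consequently
$$|\dot u|\le C,\qquad D(\chi_t)\ge C^{-1},\qquad G^i\lambda_i\le|F'(S)|\,S\le C. \tag{6}$$

### Step 1: a differential inequality and long-time existence

Let $A>0$ be diagonal and let $B$ be any complex matrix. For small $z\in\mathbb C$ put
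$$A(z)=(I+zA^{-1}B^*)^*A(I+zA^{-1}B^*)=A+zB^*+\bar zB+|z|^2BA^{-1}B^* .$$
Then $A(z)^{-1}=N(z)N(z)^*$ with $N$ holomorphic. By the Cauchy–Binet formula, $\log S(A(z))$ is subharmonic. Our assumptions on $F$ say that $y\mapsto F(e^y)$ is concave and decreasing. So $G(A(z))$ is superharmonic, which at $z=0$ reads
$$G''_A(B,B^*)\le-\sum_{i,j}G^i\frac{|B_{ij}|^2}{\lambda_j}. \tag{7}$$
In particular $G$ is concave.

Apply $\Delta_\omega$ to the flow, commute derivatives, and use (7) with $B=\nabla_p\chi_t$. This gives
$$L\tau\le C\tau\sum_iG^i-\sum_{i,j,p}G^i\frac{|\nabla_p(\chi_t)_{i\bar j}|^2}{\lambda_j}.$$
Since $\chi_t$ is closed,
$$|\partial_i\tau|^2=\Big|\sum_j\nabla_j(\chi_t)_{i\bar j}\Big|^2\le\tau\sum_j\frac{|\nabla_j(\chi_t)_{i\bar j}|^2}{\lambda_j}.$$
Therefore
$$L\log\tau\le C_0\sum_iG^i. \tag{8}$$

By (6), $Lu\ge C^{-1}\sum G^i-C$. So $L(\log\tau-\Lambda u)$ is bounded above for large $\Lambda$, and $\tau$ is bounded on finite time intervals.

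Wherever $\tau$ is bounded, (6) makes the equation uniformly parabolic. The Krylov–Safonov estimate then applies to $\dot u$, and the complex Evans–Krylov estimate [TWWY] applies on time slices. Schauder theory gives interior bounds for all derivatives of $\chi_t$. In particular the flow exists for all time.

### Step 2: sublinear growth

We claim that for every $\eta>0$ there is $C_\eta$ with
$$u_t\le u_s+\eta(t-s)+C_\eta\qquad(0\le s\le t). \tag{9}$$
The comparison principle gives $u_t-u_s\le M(t-s)$. So it suffices to show that $\limsup M(t)/t\le0$.

Suppose instead that $M(t_j)/t_j\to b>0$ with $t_j\to\infty$. The functions $u_t-M(t)$ are bounded in $L^1$, so $u_{t_j}/t_j\to b$ in $L^1$. Let $\bar\chi_t=t^{-1}\int_0^t\chi_s\,ds$. Concavity gives $G(\bar\chi_t)\ge u_t/t$, that is,
$$S(\bar\chi_t)\le F^{-1}\big(F(\zeta)+u_t/t\big).$$
The argument of $F^{-1}$ stays in $F([c_1,c_2])$. Along $t_j$, the right side therefore tends in $L^1$ to the constant $F^{-1}(F(\zeta)+b)<\zeta$. By Lemma 2(a), a weak limit of $\bar\chi_{t_j}$ contradicts the definition of $\zeta$. This proves (9).

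### Step 3: estimates uniform in time

Let $\psi$ be any barrier. We show that there are $C,\Lambda$, independent of $t$, with
$$u_t-M(t)\ge\psi-C,\qquad\tau\le Ce^{-\Lambda\psi}. \tag{10}$$

For small $\delta>0$, the form $B=\chi_\psi-\delta\omega$ satisfies $B\ge\delta\omega$ and $P(B)\le\zeta-2\delta$ outside $Z_\psi$. At a point, let $\Pi$ be the rank one projection onto an eigenvector for $\lambda_n(\chi_t)$. For $K>0$ we have $\lambda_i(B+K\Pi)\ge\lambda_i(B)$ and $\lambda_n(B+K\Pi)\ge K$. Hence
$$S(B+K\Pi)\le P(B)+C/K\le\zeta-\delta$$
for a fixed large $K$.

Put $3\theta=F(\zeta-\delta)-F(\zeta)>0$. By concavity of $G$,
$$L(u-\psi)=G(\chi_t)+G'_{\chi_t}(B-\chi_t)+\delta\sum G^i\ge3\theta-KG^n+\delta\sum G^i .$$
By (6), $G^n\le C/\tau$. So $KG^n\le\theta$ once $\tau\ge\tau_0$, for a fixed $\tau_0\ge\sup\tau(\cdot,0)$. Take $\Lambda>C_0/\delta$ and set
$$H=\log\tau-\Lambda(u-\psi-\theta t).$$
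By (8), $LH<0$ wherever $\tau\ge\tau_0$.

The function $H$ tends to $-\infty$ along $Z_\psi$. Its maximum over $(X\setminus Z_\psi)\times[0,t]$ is therefore attained, at some time $s$, at a point where $\tau\le\tau_0$. Let $\mu(t)=\min(u_t-\psi)$. By (9), $\mu(s)-\theta s\ge\mu(t)-\theta t-C$. It follows that
$$\tau(\cdot,t)\le Ce^{\Lambda(u_t-\psi-\mu(t))}. \tag{11}$$

It remains to compare $\mu$ with $M$. Let $f=e^{-\Lambda(u_t-\psi-\mu(t))}$, extended by $0$ on $Z_\psi$. It is continuous and has maximum $1$. By (11),
$$dd^cf\ge-\Lambda f\chi_t\ge-C\omega$$
outside $Z_\psi$, and hence on $X$.

Apply the submean inequality on a ball of fixed small radius around a maximum point of $f$. It shows that $f\ge1/2$ on a set of measure at least $C^{-1}$. On that set $u_t\le\mu(t)+C$. Since $\int(M(t)-u_t)\le C$, we get $M(t)\le\mu(t)+C$. Together with (11), this proves (10).

Now choose a barrier with $Z_\psi=Z$. Then (10) and (6) give the two-sided bound in Theorem A(3). They also give bounds for all derivatives of $\chi_t$ on compact subsets of $X\setminus Z$, uniformly for $t\ge1$.

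### Step 4: the limit

Write $S=S(\chi_t)$, and put
$$\Theta=nS\chi_t^{n-1}-\sum_{k<n}a_k\binom nk(n-k)\chi_t^{n-k-1}\wedge\omega^k .$$
This form is positive, because $\Theta\wedge\xi=-S'_{\chi_t}(\xi)\,\chi_t^n$ for every $(1,1)$-form $\xi$. Differentiating and integrating by parts gives
$$\frac d{dt}\int S^2\chi_t^n=2\int F'(S)\,i\partial S\wedge\bar\partial S\wedge\Theta\le0 .$$
By Step 3, $\int_1^\infty\int_U|\nabla S|^2\,dt<\infty$ for each $U\Subset X\setminus Z$. The derivative bounds then imply that $\nabla S\to0$ locally uniformly on $X\setminus Z$.

Every sequence $t_j\to\infty$ has a subsequence along which $u_t-M(t)$ converges in $L^1(X)$ and in $C^\infty_{\rm loc}(X\setminus Z)$. The limit $v$ is $\chi$-psh with $\sup v=0$. On the connected set $X\setminus Z$, the function $S(\chi_v)$ is a constant $b$.

By (10), for every barrier $\psi$ we have $v\ge\psi-C_\psi$. Lemma 8 and Proposition 7(a) give $b\le\zeta$. Hence $b=\zeta$, and $\chi_v=T$ by Proposition 5. The limit does not depend on the sequence, so Theorem A(3) follows.

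Equation (2) holds outside $Z$, and neither side charges $Z$. If $R\in\mathcal T$ solves (2) and $R_{ac}>0$ a.e., then (F3) gives $S(R)\le\zeta$. So $R=T$.

If $Z=\emptyset$, then $T$ is a smooth solution, and integration gives $\zeta=c$. Conversely, suppose a Kähler form $\chi_v$ solves $S=c$. Lemma 8 and Proposition 7(a) give $c\le\zeta$. Then $\max P(\chi_v)<\zeta$, so $Z=\emptyset$. With Proposition 7, this proves Theorem A(2).

## 7. The birational formula and the Lelong numbers

**Proof that $\zeta\le\zeta_{\rm bir}$.** Let $\gamma=\pi^*\alpha-E$ be nef and big, and let $R'\in\gamma$ have minimal singularities. Put $R=\pi_*(R'+[E])\in\mathcal T$. By (F1), $R$ satisfies the hypotheses of (F2), and $W(R)/V(R)$ is the slope of $\gamma$. By Proposition 4 this slope is at least $\zeta$.

**Proof that $\zeta_{\rm bir}\le\zeta$.** Write $T=\chi_u$ with $\sup u=0$, and let $\psi$ be a barrier with $Z_\psi=Z$. By (10), $|u|$ and $|\Delta_\omega u|$ are bounded by a constant times a power of $1/d_Z$. The interior gradient estimate gives $|\nabla u|\le Cd_Z^{-N}$ for some $N\ge1$.

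Apply (F4) to $u$, taking $r$ to be a small constant times $d_Z(x)^N$. We obtain
$$u\le\tilde u_m\le u+C+\frac Cm|\log d_Z|\le u-s_m\psi+C',\qquad 0<s_m=O(1/m).$$
Let $R_m=(1+\varepsilon_m)\chi+dd^c\tilde u_m\ge0$. Then $T+\varepsilon_m\chi$ is more singular than $R_m$. Also $R_m+s_m\chi_\psi$ is more singular than $T+(\varepsilon_m+s_m)\chi$. By (F1), for every $p$,
$$\int\langle T^p\rangle\wedge\omega^{n-p}\le\int\langle R_m^p\rangle\wedge\omega^{n-p}\le\int\langle T^p\rangle\wedge\omega^{n-p}+O(\varepsilon_m+s_m).$$

On a log resolution $\pi$ of $\tilde u_m$, write $\pi^*R_m/(1+\varepsilon_m)=R_m'+[E_m]$, where $R'_m\ge0$ has bounded local potentials. The class of $R'_m$ is nef, and it is big because its volume is positive. Its slope tends to $W(T)/V(T)=\zeta$. This completes the proof of Theorem A(1).

**Proof of Theorem A(4).** Let $T'$ be the current associated with another Kähler form $\omega'\in\beta$. By part (1), the two thresholds agree. The number $W(T)$ does not change when $\omega$ is replaced by $\omega'$, because $\langle T^p\rangle$ is closed.

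Apply Proposition 4 for $\omega'$, with $R=T$ and $h=0$. By Proposition 5, the resulting current is $T'$. So $\nu(T',\cdot)\ge\nu(T,\cdot)$. Equality follows by symmetry. $\square$

## 8. The manifolds of Fang and Lai, without symmetry

Let $X=\mathbb P(\mathcal O\oplus\mathcal O(-1)^{\oplus(m+1)})$ be the bundle of lines over $\mathbb P^l$, and let $P_0=\mathbb P(\mathcal O)$ be its zero section. Let $D_H$ be the pullback of the hyperplane class and $D_\infty$ the divisor at infinity.

Let $\pi$ be the blow-up of $P_0$, with exceptional divisor $E$. For $m=0$ we take $\pi=\mathrm{id}$ and $E=P_0$. Normalize $\alpha=D_H+b'D_\infty$. For $0\le s<b'$ the class $\pi^*\alpha-sE$ is nef and big; let $c(s)$ be its slope.

**Corollary B.** Let $\omega$ and $\chi\in\alpha$ be arbitrary Kähler forms on $X$. Then the flow (1) converges to $T$ as currents on $X$ and smoothly on $X\setminus P_0$. We have $\zeta=\min_{[0,b')}c(s)$. At every point of $P_0$, the Lelong number of $T$ is the largest minimizer $s_0$ of $c(s)$. If $\omega$ satisfies the Calabi ansatz, then so does $T$, whatever the initial metric.

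*Proof.* Consider the bundle automorphisms $(t,\xi)\mapsto(t+\ell(\xi),g\xi)$, with $\ell\in H^0(\mathcal O(1))^{m+1}$ and $g\in GL_{m+1}$. Together with $SL_{l+1}$ they act transitively on $X\setminus P_0$. Theorem A(2) therefore gives $Z\subset P_0$.

By parts (1) and (4) of Theorem A, we may now assume that $\omega$ satisfies the Calabi ansatz. By uniqueness, $T$ is invariant under $U(l+1)\times U(m+1)$. Thus
$$T=\omega_{FS}+\tfrac1{2\pi}dd^cv(\rho),\qquad\rho=\log|\xi|^2,$$
on $X\setminus(P_0\cup D_\infty)$. Here $v'$ increases from some $s_0\in[0,b')$ to $b'$, and $s_0$ is the Lelong number of $T$ along $P_0$.

A form $a\,\omega_{FS}+\frac1{2\pi}dd^cw(\rho)$ has volume a fixed constant times $\int(a+w')^l(w')^mw''\,d\rho$. This depends only on $a$ and the end values of $w'$. Applying it to $T+t\omega$ shows that the mixed masses of $T$ are the intersection numbers of $\pi^*\alpha-s_0E$ with $\pi^*\beta$. Hence $\zeta=c(s_0)$, and $s_0$ minimizes $c(s)$ by Theorem A(1).

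Suppose also that $c(s)=\zeta$. Apply Proposition 4 with $h=0$ to a current of the same type with end values $s$ and $b'$. The resulting current is $T$, so $s_0\ge s$. $\square$

For example, let $X=\mathrm{Bl}_p\mathbb P^n$ and $S=\sigma_k(\lambda^{-1})$ with $k<n$. Let $\omega\in aH-E$ and $\chi\in bH-E$ be arbitrary Kähler forms. The slope of $bH-xE$ is
$$\binom nk\frac{a^kb^{n-k}-x^{n-k}}{b^n-x^n}.$$
Its derivative in $x$ has the sign of
$$na^k-(n-k)(b/x)^k-k(x/b)^{n-k}.$$
This expression increases strictly on $(0,b)$, from $-\infty$ to $n(a^k-1)>0$. Let $x_0$ be its zero. Corollary B gives
$$\chi_{\varphi_t}\longrightarrow T_0+\max(x_0-1,0)\,[E],$$
where $T_0$ is smooth outside $E$ and has zero Lelong numbers. This is the concentration formula of [FL, Main Theorem 1], with no symmetry assumption on either metric.
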